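\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\Sh}{\mathcal S}
\newcommand{\Pa}{\mathcal P}
\newcommand{\Hb}{\mathcal H}
\newcommand{\mk}{\mathfrak m}
\newcommand{\pk}{\mathfrak p}
\newcommand{\sep}{\operatorname{sep}}

\title{Universality via specification for actions of amenable groups, with and without a null set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a faithful action with specification of a countably infinite amenable group on a compact metric space is almost Borel universal. This follows from a general criterion which, for $\Z^d$, contains the theorem of Chandgotia and Meyerovitch and shows that its marker hypothesis is unnecessary. Amenability cannot be omitted. The null set cannot be omitted either, even for $\Z$, but it can when the target is a subshift and the source is hyperfinite. As a consequence, strongly irreducible $\Z^d$-subshifts of positive entropy, proper $3$-colorings and domino tilings contain a Borel copy of every free system of smaller entropy.
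\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $G$ be a countably infinite group. A \emph{Borel system} is a Borel action of $G$ on a standard Borel space, and a \emph{topological system} is a continuous action on a compact metric space. An \emph{embedding} is an injective equivariant Borel map. A Borel set is \emph{null} if every invariant probability measure gives it measure zero, and \emph{full} if its complement is null. A system \emph{almost Borel embeds} in another if some full invariant subset of it embeds.

Chandgotia and Meyerovitch \cite[Theorem 1.1]{CM} proved that if a topological $\Z^d$-system has a flexible marker sequence, then every free Borel system whose entropy is less than that of the sequence almost Borel embeds in it. They asked whether specification implies universality for other groups, and whether the null set is needed \cite[Section 13, Questions 5 and 2]{CM}. We answer both questions. Our main result is the following.

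\begin{thm}\label{thm:main}
Let $G$ be amenable, let $X$ be a topological system with a flexible family $\C$, and let $Y$ be a free Borel system. If every ergodic measure on $Y$ has entropy less than $h(\C)$, or if $h(\C)=\infty$, then $Y$ almost Borel embeds in $X$.
\end{thm}

Flexible families are defined in Section~\ref{sec:flex}. Every faithful system with specification has one with $h(\C)=h(X)$. Every flexible sequence of positive entropy in the sense of \cite{CM} gives one of at least the same entropy, whether or not it has the marker property. Thus Theorem~\ref{thm:main} strengthens \cite[Theorem 1.1]{CM} already for $\Z^d$: it needs neither markers nor a uniform entropy gap.

For subshifts we can also treat the null set. Call a subshift \emph{hereditary} if it is closed under replacing any set of symbols by a fixed symbol $0$.

\begin{thm}\label{thm:borel}
Let $G$ be amenable and let $X$ be a faithful subshift with specification. Let $Y$ be a free Borel system all of whose ergodic measures have entropy less than $h(X)$. If the orbit relation of $Y$ is hyperfinite, or if $X$ is hereditary, then all of $Y$ embeds in $X$.
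\end{thm}

The next theorem shows that Theorem~\ref{thm:main} has no analogue for any non-amenable group, and that Theorem~\ref{thm:borel} fails for general topological systems.

\begin{thm}\label{thm:neg}
\begin{enumerate}
\item[(i)] Every non-amenable $G$ has a faithful system with specification whose only invariant probability measure is the point mass at a fixed point.
\item[(ii)] For every $d\ge1$ there is a faithful $\Z^d$-system that has specification and a flexible marker sequence of positive entropy, but in which a certain free action by rotations of the circle does not embed.
\end{enumerate}
\end{thm}

\subsection{Brief survey of earlier results}
Krieger \cite{Kr} proved that the full shift realizes every free ergodic transformation of smaller entropy. Robinson and \c{S}ahin \cite{RS} obtained such a result for a class of $\Z^d$-shifts of finite type. Quas and Soo \cite{QS} obtained one for $\Z$-systems with a weak form of specification under two extra hypotheses, which were removed in \cite{Bu,CM}. Krieger's theorem was extended to amenable groups in \cite{DP} and to all countable groups by Seward \cite{Se}.

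Apart from \cite{CM}, the closest predecessor of Theorem~\ref{thm:main} is due to Downarowicz, Weiss, Wi\c{e}cek and Zhang \cite{DWWZ}. They showed that a \emph{subshift} with specification and a free point, over an amenable group, realizes each free ergodic system of smaller entropy. Theorem~\ref{thm:main} allows any compact target and handles all measures with one map.

Almost Borel embeddings were introduced by Hochman \cite{H1}, who later removed the null set for mixing $\Z$-shifts of finite type \cite{H2}. The difficulty there is to find finite generators when there is no invariant probability measure; Tserunyan \cite{Ts} had done this for $\sigma$-compact actions. Hochman and Seward have announced the corresponding generator theorem for countable groups, as reported in \cite{CM,CU}. We know of no published proof. We need a relative version for free actions, which we prove as Theorem~\ref{thm:compress}, and we claim no priority for the non-relative statement. Chandgotia and Unger \cite{CU} embedded the free part of any \emph{subshift} of smaller entropy in several $\Z^d$-subshifts, and left full universality open.

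Related to Theorem~\ref{thm:neg}(i), Frisch, Seward and Zucker \cite{FSZ} constructed a subshift over the free group that has no invariant measure and satisfies a weakening of specification.

\subsection{Some corollaries}
The first corollary combines Theorems~\ref{thm:main} and~\ref{thm:neg}(i) with Proposition~\ref{prop:examples}(a).

\begin{cor}\label{cor:spec}
If $G$ is amenable, then a faithful system $X$ with specification has positive entropy, and every free Borel system whose ergodic measures have entropy less than $h(X)$ almost Borel embeds in $X$. If $G$ is not amenable, then some faithful system with specification realizes no free probability-preserving action at all.
\end{cor}

Call $X$ \emph{Borel universal} if every free Borel system whose ergodic measures have entropy less than $h(X)$ embeds in $X$. Borel actions of abelian groups \cite{GJ} and free Borel actions of polycyclic groups \cite{CJMST} are hyperfinite. Over these groups, then, every faithful subshift with specification is Borel universal. The hereditary case of Theorem~\ref{thm:borel} shows that full shifts are Borel universal over every amenable group. We also settle the motivating examples of \cite{CM,CU}, which need not have specification.

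\begin{cor}\label{cor:Zd}
Let $d\ge2$. Each of the following $\Z^d$-subshifts is Borel universal whenever its entropy is positive: the graph homomorphisms from $\Z^d$ to a finite connected non-bipartite graph (for instance proper $3$-colorings), the domino tilings, and the proper edge colorings with $k\ge 2d$ colors.
\end{cor}

\subsection{Main idea and outline of the proof}
As in \cite{CM}, the embedding is a limit of maps obtained by gluing orbit segments along larger and larger tiles. Each gluing destroys some information. We decide in advance where this will happen and write the data only once, on tiles that are never damaged. It remains to ensure that the image point reveals which tiles those are.

For this we use markers of increasing size. All of them are built from tiles of one fixed level, and each can be recognized after a fixed fraction of it has been destroyed. They come from a random construction that uses an entropy gap in place of a marker hypothesis. The tiling at stage $j$ is a local function of the markers of stage $j$, and these are so large that the gluings up to that stage cannot hide them. The damaged region can therefore be recovered from the top down. The data are then supplied by a generator theorem relative to a free factor.

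\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains preliminaries and Section~\ref{sec:gen} the generator theorems. Section~\ref{sec:flex} introduces flexible families and Section~\ref{sec:markers} constructs the markers. Theorems~\ref{thm:main}, \ref{thm:borel} and~\ref{thm:neg} are proved in Sections~\ref{sec:almost}, \ref{sec:borel} and~\ref{sec:neg}. Section~\ref{sec:questions} lists what remains open.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Borel and topological systems}
The group $G$ acts on the left and is amenable except in Sections~\ref{sec:compress} and~\ref{sec:neg}. We fix finite symmetric sets $e\in K_0\subset K_1\subset\cdots$ with union $G$. Logarithms are to base $2$, $\Hb$ is the binary entropy function, and $0\in\N$. Shifts act by $(gx)(h)=x(hg)$. An action is \emph{faithful} if only $e$ acts trivially. A set $R\subset Y$ is \emph{syndetic} if $KR=Y$ for some finite $K$.

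For a topological system $(X,d)$ put $d_F(x,x')=\max_{g\in F}d(gx,gx')$. Let $\sep_\epsilon(C,F)$ be the largest size of a subset of $C$ whose points are more than $\epsilon$ apart in $d_F$. The system has \emph{specification} if for every $\epsilon>0$ there is a finite $K\subset G$ with the following property: given points $x_1,\dots,x_k$ and finite sets $A_1,\dots,A_k$ with $KA_i\cap A_j=\emptyset$ for $i\ne j$, some $x$ satisfies $d_{A_i}(x,x_i)\le\epsilon$ for all $i$. For subshifts this is strong irreducibility \cite[Proposition A.1]{Li}.

We use the following known facts, valid for every $G$.
\begin{enumerate}
\item[(B1)] A Borel graph with degrees less than $q$ has a Borel proper $q$-coloring and a Borel maximal independent set \cite{KST}.
\item[(B2)] If $Y$ has an invariant probability measure, there is an invariant Borel map $y\mapsto\mu_y$ into the ergodic measures such that $\mu_y=\mu$ almost surely, for each ergodic $\mu$. An invariant Borel set is null as soon as all ergodic measures vanish on it \cite[Theorem 3.3]{KM}.
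\item[(B3)] If $Y$ has no invariant probability measure and $R\subset Y$ is Borel and syndetic, there is a Borel injection $\iota:Y\times\N\to R$ with $\iota(y,i)\in Gy$.
\item[(B4)] If $Y$ is free and $R\subset Y$ is Borel and syndetic, there is a Borel $f:Y\to\{0,1\}$, vanishing off $R$, such that $(f(gy))_{g\in G}$ has trivial stabilizer for every $y$ \cite[Theorem 1.1(1)]{ST}.
\end{enumerate}
To obtain (B3), note that a probability measure invariant for the orbit relation restricted to $R$ would extend to a finite invariant measure on $Y$. So the restricted relation is compressible by Nadkarni's theorem \cite[Theorem 4.3.1]{BK}, and $R\times\N$ injects into $R$ along orbits \cite[Section 2]{DJK}. Finally $Y$ injects into $R\times\N$ along orbits.

Let $R$ be a syndetic Borel set in a free system and let $k\geq1$. Choose a finite $H$ such that every $Hy$ contains $k$ points of $R$, and a maximal Borel set $Z$ with the sets $Hz$ pairwise disjoint. Then $Z$ is syndetic and each $z\in Z$ \emph{owns} $k$ points of $R\cap Hz$. In particular, by iteration, $R$ contains infinitely many disjoint syndetic Borel sets.

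\subsection{Packings}
A finite set $V\subset G$ is \emph{$(K,\delta)$-invariant} if $Kv\subset V$ for all but $\delta|V|$ points $v\in V$. ``Sufficiently invariant'' means $(K,\delta)$-invariant for suitable finite $K$ and $\delta>0$. Such sets are large, and $|K'V\setminus V|/|V|$ is small for any given finite $K'$. A Borel set $A$ in a free system $Y$ is \emph{$\alpha$-thin} if $|Vy\cap A|\le\alpha|V|$ for all $y$ and all sufficiently invariant $V$. Then $\mu(A)\le\alpha$ for every invariant probability measure $\mu$.

A \emph{shape} is a finite set $S\subset G$ containing $e$. A \emph{tile} is a pair $(S,p)$, where the \emph{base point} $p$ lies in $G$ or in a free system; we identify it with the set $Sp$. A \emph{packing} is a family of disjoint tiles with finitely many shapes. Packings of Borel systems are always Borel.

For a finite $R\subset G$, an \emph{$R$-coloring} of a free system is a Borel map $\chi$ into a finite set with $\chi(ry)\ne\chi(y)$ for all $r\in R\setminus\{e\}$. These exist by (B1). An object is \emph{locally determined} by $\chi$ if, for some finite $U$, its value at $y$ is a function of $(\chi(uy))_{u\in U}$.

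The next lemma is the Ornstein--Weiss construction \cite{OW} in the local form of \cite{DH}. We include a proof because we need its last sentence.

\begin{lem}\label{lem:OW}
For every finite $K$ and $0<\eta<1$ there are a finite family $\mathcal O$ of $(K,\eta)$-invariant shapes with $\sum_{S\in\mathcal O}2^{-\eta|S|}\le1$ and a finite set $R$ with the following property. Every $R$-coloring of a free system $Y$ locally determines a packing with shapes in $\mathcal O$ such that, for all $y$ and all sufficiently invariant $V$, the tiles inside $Vy$ cover at least $(1-\eta)|V|$ points. The invariance required of $V$ depends only on $K$ and $\eta$.
\end{lem}

\begin{proof}
Take $\alpha>0$ with $2(|K|+1)\alpha\le\eta$ and $\Hb(\alpha)\le\eta/4$, and take $m$ with $(1-\alpha)^m<\alpha/2$. Choose large $(K,\alpha)$-invariant shapes $F_m,\dots,F_1$, in this order, with $|F_i^{-1}F_k\setminus F_k|\le\alpha|F_k|/4$ for $k<i$. Let $\mathcal O$ consist of the subsets of some $F_i$ of size at least $(1-\alpha)|F_i|$, each translated on the right so as to contain $e$. These are $(K,\eta)$-invariant, and the sum in question is at most $\sum_i2^{-\eta|F_i|/4}\le1$. Put $R=\bigcup_iF_i^{-1}F_i$.

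For $i=1,\dots,m$ in turn, and for each color in turn, inspect the points $p$ of that color; their sets $F_ip$ are disjoint. If at most $\alpha|F_i|$ points of $F_ip$ are already covered, make the rest of $F_ip$ a tile. Let $A_i$ be the set covered after round $i$. Then
\begin{enumerate}
\item[(a)] $F_ip\subset A_i$ whenever $p$ produced a tile in round $i$;
\item[(b)] $|F_ip\cap A_i|>\alpha|F_i|$ for every $p$.
\end{enumerate}
The packings of $G$ by such tiles that satisfy (a) and (b), with the round and the point $p$ recorded for each tile, form a subshift $\Omega$. It does not depend on the coloring.

Fix an invariant measure on $\Omega$, and let $a_i$ be the probability that $e\in A_i$, with $a_0=0$. By (a), $A_{i-1}$ is the union of the sets $F_kp$ over the tiles of rounds $k<i$. Hence $F_i^{-1}A_{i-1}\setminus A_{i-1}$ has density at most $\alpha/(4(1-\alpha))\le\alpha/2$, so $F_i$ misses $A_{i-1}$ with probability at least $1-a_{i-1}-\alpha/2$. By (b), $a_i-a_{i-1}\ge\alpha(1-a_{i-1}-\alpha/2)$. It follows that $1-a_m\le(1-\alpha)^m+\alpha/2<\alpha$.

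This holds for every invariant measure. By compactness, every element of $\Omega$ therefore covers at least $(1-\alpha)|V|$ points of every sufficiently invariant $V$. The tiles that cross the boundary of such a $V$ account for at most $\alpha|V|$ of these points.
\end{proof}

\subsection{Two reductions}
Both parts of the next lemma are adapted from Hochman \cite{H1,H2}.

\begin{lem}\label{lem:reduce}
Let $X,Y$ be Borel systems.
\begin{enumerate}
\item[(a)] Suppose that every ergodic measure on $Y$ has entropy less than $h$. Suppose also that, for each $t<h$, every invariant Borel subset of $Y$ whose ergodic measures have entropy at most $t$ almost Borel embeds in $X$. Then $Y$ almost Borel embeds in $X$.
\item[(b)] Suppose that $Y$ almost Borel embeds in $X$, and that $N\times\N$ embeds in $X$ for every null invariant $N\subset Y$, where $G$ acts trivially on $\N$. Then $Y$ embeds in $X$.
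\end{enumerate}
\end{lem}

\begin{proof}
(a) Take $0=t_0<t_1<\cdots$ tending to $h$, and embed a full subset of each set $\{y:t_k\le h(\mu_y)<t_{k+1}\}$. Embeddings preserve entropy, so any two of the images meet in a null set. Delete the preimages of these intersections.

(b) Let $\rho$ embed $Y\setminus N$, where $N$ is null and invariant, and let $U\subset X$ be a copy of $N\times\N$. Then $N'=\rho^{-1}(U)$ embeds in $N\times\N$, hence so does $N\sqcup N'$. Send $N\sqcup N'$ into $U$ and use $\rho$ elsewhere.
\end{proof}

\section{Generator theorems relative to a free factor}\label{sec:gen}

In this section $\pi:Y\to M$ is an equivariant Borel map into a free Borel system. For a Borel function $b$ on $Y$, we write $(\pi,b)$ for the equivariant map $y\mapsto(\pi y,(b(gy))_{g\in G})$.

\subsection{Storing words}
Greedy storage of prefix codes is a familiar device; compare \cite{Se}.

\begin{lem}\label{lem:store}
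Let $\Sigma\subset Y\times\N$ be a Borel set of \emph{slots}. Suppose that each $y$ is assigned, in a Borel way, a finite binary prefix code and a word $w(y)$ of that code. Then there are a Borel map $b:\Sigma\to\{0,1\}$ and an invariant Borel set $Y'$ such that:
\begin{enumerate}
\item[(i)] $\mu(Y')=1$ for every ergodic $\mu$ with $\int|w(y)|\,d\mu<\int|\Sigma_y|\,d\mu$;
\item[(ii)] if $y,y'\in Y'$, and for every $g$ the points $gy,gy'$ have the same slots, the same code and the same values of $b$, then $w(y)=w(y')$.
\end{enumerate}
\end{lem}

\begin{proof}
Enumerate $G\times\N$ as $(g_k,i_k)$. At step $k$, each $y$ that has not finished its word writes its next bit in $(g_ky,i_k)$, provided that this is a slot and is still empty. Slots that stay empty get the value $0$. Let $Y'$ be the union of the orbits on which every word is finished.

If some word is never finished, then every slot over its orbit gets filled. So if $\mu(Y')=0$, and $Y_k$ is the set of points that write at step $k$, then
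\[
\int|\Sigma_y|\,d\mu=\sum_k\mu(g_kY_k)=\sum_k\mu(Y_k)\le\int|w|\,d\mu .
\]
This proves (i). For (ii), induction on $k$ shows that the process runs identically along the two orbits, because the bits written so far determine whether a word of a prefix code is finished.
\end{proof}

\subsection{Generators on a full set}

\begin{prop}\label{prop:gen}
Let $r:M\to\N$ be Borel and let $\eta>0$. Suppose that every ergodic $\mu$ on $Y$ satisfies $h(\mu)+\eta\le\int r\circ\pi\,d\mu$, where both sides may be infinite. Then there is a Borel function $b$ with $b(y)\in\{0,1\}^{r(\pi y)}$ such that $(\pi,b)$ is injective on a full invariant set.
\end{prop}

\begin{proof}
We may assume that $Y$ has an invariant probability measure. The slots are the pairs $(y,i)$ with $i<r(\pi y)$. Identify $M$ with a Borel subset of $[0,1)$, let $m\mapsto\nu_m$ be its ergodic decomposition, and put
\[
u(m,i)=\int|\{i'<r(m'):m'+i'\le m+i\}|\,d\nu_m(m').
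\]
Invariant probability measures on $M$ have no atoms. So for an ergodic $\mu$ and an interval $I\subset[0,\int r\circ\pi\,d\mu)$, the expected number of slots $(y,i)$ with $u(\pi y,i)\in I$ is the length of $I$.

Code the ergodic measures injectively by binary sequences, in a Borel way. Write the $k$-th digit of $\mu_y$, for $k\geq1$, in all slots with $u\in[2^{-k-1}\eta,2^{-k}\eta)$. On a full set, $(\pi,b)(y)$ now determines $\mu_y$.

Let $\Pa_0,\Pa_1,\dots$ be increasing finite Borel partitions that separate points, with $\Pa_0$ trivial. Write $\Pa^F(y)=(\Pa(gy))_{g\in F}$, and let $h_k$ be the entropy of the process $\Pa_k$ under $\mu=\mu_y$. Starting at $\eta/2$, reserve consecutive intervals $I_k$ of lengths $h_k-h_{k-1}+2^{-k-1}\eta$, for $k\geq1$. They fit, since $h_k\le h(\mu)$. We will store $\Pa_k$, given $\Pa_{k-1}$, in the slots with $u\in I_k$.

By Lemma~\ref{lem:OW} there is a sequence of partitions of $M$ into tiles, in which each tile is either a singleton or increasingly invariant, and the measure of the singletons tends to zero. Pull one of them back to $Y$. Let $Z_S$ be the set of base points of shape $S$, and let $\mu_S=\mu(\cdot\mid Z_S)$. Each $p\in Z_S$ takes the word for $\Pa_k^S(p)$ in an optimal prefix code for its $\mu_S$-distribution given $\Pa_{k-1}^S(p)$. All possible names receive words, and ties between codes are broken by a fixed rule. Other points take the empty word. The expected length is at most
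\begin{equation}\label{eq:length}
\sum_S\mu(Z_S)\bigl(H_{\mu_S}(\Pa_k^S\mid\Pa_{k-1}^S)+2\bigr).
\end{equation}
Fix a shape $F$. The sets $Fg\cap S$ cover each point of $S$ exactly $|F|$ times, so Shearer's inequality gives
\[
H_{\mu_S}(\Pa_k^S\mid\Pa_{k-1}^S)\le\frac1{|F|}\sum_{g\in S}H_{g\mu_S}(\Pa_k^F\mid\Pa_{k-1}^F)+|\{g\in F^{-1}S:Fg\not\subset S\}|\log|\Pa_k| .
\]
Conditional entropy is concave in the measure, and $\sum_S\sum_{g\in S}\mu(Z_S)\,g\mu_S=\mu$. Hence the upper limit of \eqref{eq:length} along our sequence of partitions is at most $H_\mu(\Pa_k^F\mid\Pa_{k-1}^F)/|F|$. This tends to $h_k-h_{k-1}$ as $F$ becomes invariant.

Use the first partition for which \eqref{eq:length} is less than the length of $I_k$. This choice is Borel in $\mu$, so Lemma~\ref{lem:store} applies. The slots and codes at stage $k$ depend only on $\pi y$, on $\mu_y$ and on the values of $\Pa_{k-1}$ along the orbit. By induction on $k$, on a full invariant set $(\pi,b)(y)$ determines every $\Pa_k(y)$.
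\end{proof}

\subsection{Generators when there is no invariant measure}\label{sec:compress}
Here $G$ is any countably infinite group. The proof below combines two earlier ideas: passing to a finitely additive measure \cite{Ts}, and exploiting a loss of mass at infinity \cite{H2}.

\begin{thm}\label{thm:compress}
Suppose that $Y$ has no invariant probability measure, and let $R\subset M$ be Borel and syndetic. Then there is a Borel $b:Y\to\{0,1\}$, vanishing off $\pi^{-1}R$, such that $(\pi,b)$ is injective on $Y$.
\end{thm}

\begin{proof}
Take a syndetic set $Z\subset M$ each of whose points owns three points of $R$. It suffices to find three binary functions $b_1,b_2,b_3$, vanishing off $\hat Z=\pi^{-1}Z$, such that $(\pi,b_1,b_2,b_3)$ is injective.

\emph{Step 1: it suffices to find a null factor.} Suppose that $\phi=(\pi,b_1,b_2)$ takes values in a null invariant Borel subset $W_0$ of $W=M\times2^G\times2^G$. By (B3) there is a Borel injection $(w,i)\mapsto\gamma(w,i)w$, with $\gamma(w,i)\in G$, from $W_0\times\N$ into the part of $W_0$ over $Z$. Identify $Y$ with a Borel subset of $2^\N$. Define $b_3(\gamma(\phi y,i)y)$ to be the $i$-th digit of $y$, and put $b_3=0$ elsewhere. This is consistent because $W_0$ is free, and $(\phi,b_3)$ determines $y$.

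Countable unions of null sets are null, so we may construct $b_1,b_2$ separately on countably many invariant Borel pieces of $Y$. If $M$ has no invariant probability measure, take $b_1=b_2=0$. Otherwise define, for $(m,\omega)\in M\times2^G$,
\[
D(m,\omega)=\mu_{(m,\omega)}\{(m',\omega'):\omega'(e)=1\}.
\]
By (B2), under any ergodic measure $D$ is almost surely equal to the probability that $\omega(e)=1$. Fix $c>0$ with $\nu(Z)\ge c$ for all invariant probability measures $\nu$ on $M$.

\emph{Step 2: compressing sparse sets.} Let $Z_1,Z_2,\dots$ be disjoint syndetic Borel subsets of $Z$. We claim that for each $j$ there are a number $0<\beta_j<2^{-j-2}c$, an invariant Borel set $W_j\subset M\times2^G$ and an equivariant Borel map $\Phi_j:M\times2^G\to2^G$ such that:
\begin{itemize}
\item $\Phi_j(m,\omega)$ is supported on $\{g:gm\in Z_j\}$;
\item $(m,\omega)\mapsto(m,\Phi_j(m,\omega))$ is injective on $W_j$;
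\item $\{D<\beta_j\}\setminus W_j$ is null.
\end{itemize}
Using a maximal disjoint family of translates of a shape of size $L$, partition $M$ in a Borel way into ordered subsets of orbits, of sizes between $L$ and $L^2$. If $\omega$ has $k$ ones in such a class, let the first point of the class take the word $1^k0$ followed by their $k$ positions. If ones have probability less than $\beta_j$, the expected length is at most $1/L+\beta_j(1+\lceil2\log L\rceil)$. Choose $L$ and then $\beta_j$ so that this is less than $\inf_\nu\nu(Z_j)$, and apply Lemma~\ref{lem:store} with one slot at each point over $Z_j$.

\emph{Step 3: finite additivity.} By (B3) there are Borel injections $f_0,f_1:\hat Z\to\hat Z$ along orbits with disjoint images. Put
\[
E_n=\{y\in\hat Z:f_0(y),f_1(y)\in K_ny\},\qquad E_{n,i,g}=\{y\in E_n:f_i(y)=gy\}.
\]
Let $\mathcal A$ be the countable algebra of subsets of $\hat Z$ generated by the sets $E_{n,i,g}$ and $gE_{n,i,g}$. Write $D_y(A)=D((\pi,1_A)(y))$. Consider the following countably many statements about $y$, where $A,B\in\mathcal A$:
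\begin{enumerate}
\item $D_y(A\cup B)=D_y(A)+D_y(B)$, for $A\cap B=\emptyset$;
\item $D_y(B)=D_y(A)$, for $B=gA$;
\item $D_y(A)\ge c$, for $A=\hat Z$;
\item if $D_y(A)<\beta_j$ then $(\pi,1_A)(y)\in W_j$.
\end{enumerate}
The set where one of these statements fails is invariant and Borel, and $(\pi,1_A,1_B)$ maps it into a null invariant Borel subset of $W$. For instance, in (1) this subset consists of the triples $(m,\omega,\omega')$ in which $\omega,\omega'$ have disjoint supports and $D(m,\omega+\omega')\ne D(m,\omega)+D(m,\omega')$. No ergodic measure is carried by it. Statements (2) and (3) are treated in the same way, and (4) by Step 2. So we may assume that all the statements hold at every $y$.

\emph{Step 4: loss of mass.} By (1) and (2), $2D_y(E_n)\le D_y(\hat Z)$. Thus the sets $B_n=\hat Z\setminus E_n$ decrease to $\emptyset$, while $D_y(B_n)\ge c/2$. On each orbit choose successively the least integers $n_1<n_2<\cdots$ with $D_y(B_{n_j})-\lim_nD_y(B_n)<\beta_j$. Define, orbit by orbit, $C_j=B_{n_j}\setminus B_{n_{j+1}}$. These Borel sets partition $B_{n_1}$, and $D_y(C_j)<\beta_j$. Let
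\[
b_1=1_{B_{n_1}},\qquad b_2(y)=\sum_j\Phi_j\bigl((\pi,1_{C_j})(y)\bigr)(e).
\]
By (4), every point $(m,\omega,\omega')$ in the image of $(\pi,b_1,b_2)$ has the following properties. For each $j$, the part of $\omega'$ over $Z_j$ equals $\Phi_j(m,\omega_j)$ for a unique $\omega_j$ with $(m,\omega_j)\in W_j$. Moreover $\omega=\sum_j\omega_j$, $D(m,\omega)\ge c/2$ and $D(m,\omega_j)<\beta_j$.

These properties define an invariant subset of $W$. By the Lusin--Souslin theorem it is Borel, and so are the maps giving the $\omega_j$. An ergodic measure on it would give $c/2\le\sum_j\beta_j\le c/4$. So it is null, and Step 1 applies.
\end{proof}

\section{Specification and flexible families}\label{sec:flex}

\begin{defn}
A \emph{flexible family} $\C$ for a topological system $X$ consists of positive numbers $\delta_n,\epsilon_n\to0$, finite nonempty families $\Sh_n$ of shapes \emph{of level $n$}, and, for each $S\in\Sh_n$, a \emph{core} $S^\circ\subset S$ and a nonempty set of \emph{words} $C_S\subset X$. Shapes of different levels are regarded as distinct. We require the following.
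\begin{enumerate}
\item[(F1)] The shapes in $\Sh_n$ become arbitrarily invariant as $n\to\infty$, they satisfy $|S^\circ|\ge(1-\delta_n)|S|$, and $\sum_{S\in\Sh_n}2^{-\delta_n|S|}\le1$.
\item[(F2)] For each $n$, every sufficiently invariant $V$ contains a packing of level $n$ that covers at least $(1-\delta_n)|V|$ points.
\item[(F3)] For each $k$ and all large $n$: if $T\in\Sh_n$, if $S_ig_i\subset T^\circ$ are disjoint tiles of level $k$, and if $w_i\in C_{S_i}$, then some $x\in C_T$ satisfies $d_{S_i^\circ}(g_ix,w_i)\le\epsilon_k$ for all $i$.
\item[(F4)] There is $\epsilon>0$ such that, for each $\theta>0$ and all large $n$: if $S\in\Sh_n$, $g\ne e$ and $|S^\circ\cap S^\circ g|\ge\theta|S|$, then $d(sgw,sw)>\epsilon$ for some $w\in C_S$ and some $s$ with $s,sg\in S^\circ$.
\end{enumerate}
The entropy of the family is
\[
h(\C)=\lim_{\epsilon\to0}\ \liminf_{n\to\infty}\ \min_{S\in\Sh_n}\frac{\log\sep_\epsilon(C_S,S^\circ)}{|S|}.
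\]
\end{defn}

The essential condition is the gluing property (F3). Conditions (F1) and (F2) concern only the group, and (F4) is a form of faithfulness.

We recall the definition from \cite[Section 5]{CM}. Write $tF_n=\{-\lfloor tn\rfloor,\dots,\lfloor tn\rfloor\}^d$ and $F_n=1F_n$. A \emph{flexible sequence} for a $\Z^d$-system consists of numbers $\delta_n,\epsilon_n\downarrow0$ with $n\delta_n\to\infty$, and finite sets $C_n\subset X$ whose points are more than $\epsilon_n$ apart in $d_{F_n}$. For each $k$ and all $n$ beyond an explicit threshold, any words of $C_k$, placed at points $v\in(1-\delta_n)F_n$ with the cubes $v+(1+\delta_k)F_k$ disjoint, must be traced on the cubes $v+F_k$ within $\epsilon_k/4$ by one point of $C_n$. The entropy of the sequence is $\lim_n\log|C_n|/|F_n|$. It is a \emph{marker} sequence if, for some $\epsilon_*>0$ and every $n$, the positions at which any configuration in $X^{\Z^d}$ is $\epsilon_*$-close on $F_n$ to a word of $C_n$ carry disjoint translates of $(1-\delta_n)F_n$.

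\begin{prop}\label{prop:examples}
\begin{enumerate}
\item[(a)] A faithful system $X$ with specification has a flexible family with $h(\C)=h(X)>0$.
\item[(b)] A flexible sequence of positive entropy gives a flexible family of at least the same entropy.
\end{enumerate}
\end{prop}

\begin{proof}
(a) For $n\geq2$ put $\delta_n=\epsilon_n=1/n$, and let $K_n'\supset K_n$ witness specification for $\epsilon_n$. Let $\Sh_n$ be the family given by Lemma~\ref{lem:OW} for $(K_n',1/n)$, with $S^\circ=\{s:K_n's\subset S\}$ and $C_S=X$. Then (F1) is clear, (F2) is Lemma~\ref{lem:OW} for $Y=G$, and (F3) is specification. The cores form F{\o}lner sequences, so $h(\C)=h(X)$.

Take distinct $a,b\in X$, and let $K=K^{-1}\ni e$ witness specification for $d(a,b)/3$. Prescribing $a$ or $b$ at the points of a maximal $K$-separated subset of a F{\o}lner set shows that $h(X)>0$. Also, for each $h\notin K$ some $z$ has $d(hz,z)\ge d(a,b)/3$. Together with faithfulness this gives $\inf_{h\ne e}\sup_zd(hz,z)>0$. For (F4), take $h=sgs^{-1}$ and $w=s^{-1}z$.

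(b) Discard the finitely many $n$ with $C_n=\emptyset$. Use the single shape $S_n=(1+\delta_n)F_n$, with core $(1-\delta_n)F_n$ and words $C_n$. After enlarging the numbers $\delta_n$ in (F1) and (F2), conditions (F1)--(F3) hold. Gluing words of $C_k$ along a grid in $S_n^\circ$ gives $|C_k|^{(1-o(1))|S_n|/|S_k|}$ points that are more than $\epsilon_k/2$ apart in $d_{S_n^\circ}$. Hence $h(\C)\ge\log|C_k|/|S_k|$ for every $k$.

It remains to check (F4). Since $h(\C)>0$, there are $k$, words $a,b\in C_k$ and $v\in S_k^\circ$ with $\alpha=d_{\{v\}}(a,b)-2\epsilon_k>0$. Let $L$ exceed the diameter of $S_k$. Given $g\neq0$ as in (F4), put $m=1$ if $\|g\|_\infty\ge L$, and $m=L$ otherwise. For large $n$, all sides of the box $S_n^\circ\cap(S_n^\circ-mg)$ are long, so it contains a translate $u+S_k$. Glue $a$ at $u$ and $b$ at $u+mg$. The values of the resulting orbit at $u+v$ and $u+v+mg$ are at least $\alpha$ apart. So its values at two consecutive points of the progression $u+v+ig\in S_n^\circ$, $0\le i\le m$, are at least $\alpha/L$ apart.
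\end{proof}

\begin{lem}\label{lem:local}
Let $\C$ be a flexible family. For each $n$ there is a finite set $R$ such that every $R$-coloring of a free system locally determines a packing of level $n$ whose tiles inside $Vy$ cover at least $(1-2\delta_n)|V|$ points, for all $y$ and all sufficiently invariant $V$. The invariance required of $V$ does not depend on the coloring.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:OW} with $\eta\le\delta_n$ and with shapes so invariant that (F2) applies to them. Subdivide each tile by a fixed packing of its shape.
\end{proof}

\section{Markers that tolerate errors}\label{sec:markers}

Fix a flexible family and numbers $0<t_0<t<t'<h(\C)$. Choose $\epsilon>0$ so that (F4) holds with $10\epsilon$, and so that $\sep_{10\epsilon}(C_S,S^\circ)\ge2^{t'|S|}$ for all shapes of large level. Partition $X$ into $Q$ sets of diameter at most $\epsilon$, called \emph{cells}. Choose $0<\theta<1/10$ with
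\begin{equation}\label{eq:theta}
(t-\theta)(1-2\theta)>t_0,\qquad t+\theta+4\theta\log Q<(t'-\theta)(1-2\theta).
\end{equation}
Now fix a large level $n_0$. Write $\delta=\delta_{n_0}$, and let $m$ and $\sigma$ be the least and greatest sizes of its shapes. We require that the two properties of $\epsilon$ hold at this level, the first for our $\theta$, and that
\[
\epsilon_{n_0}\le\frac\epsilon2,\quad 3\delta\le\frac{\theta^2}{10},\quad m\geq2,\quad tm\ge2,\quad \frac1m+\Hb\Bigl(\frac1m\Bigr)+\delta\le\theta,\quad 1+|S|^2\le2^{\theta|S|}\ \ (S\in\Sh_{n_0}).
\]
All tiles in this section have level $n_0$.

For each shape $S$, choose a set $L_S'\subset C_S$ of at least $2^{t'|S|}$ words that are more than $10\epsilon$ apart in $d_{S^\circ}$. Choose a subset $D_S\subset L'_S$ of $2^{\lfloor t|S|\rfloor}$ \emph{data words}. Form $L_S$ by adding to $L_S'$ one witness to (F4) for each $g\ne e$ with $|S^\circ\cap S^\circ g|\ge\theta|S|$. This adds at most $|S|^2$ words.

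A \emph{labeled tile} is a triple $(S,h,w)$ with $w\in L_S$. It is a \emph{data tile} if $w\in D_S$. A point $x\in X$ \emph{follows} it if $d_{S^\circ}(hx,w)\le\epsilon$.

\begin{lem}\label{lem:marker}
There is $0<\kappa\le\theta/\sigma$ such that every sufficiently invariant $V$ has labeled packings $\mk^1,\dots,\mk^q$, with $q=|V|^9$, satisfying the two conditions below. Say that $x$ \emph{displays} $\mk^\ell$ if it follows all but at most $\kappa|V|$ of its tiles.
\begin{enumerate}
\item[(M1)] If $x$ follows all the tiles of a packing of $V$ by data tiles whose cores cover at least $(1-4\theta)|V|$ points, then $x$ displays no $\mk^\ell$.
\item[(M2)] If $x$ displays $\mk^\ell$, $gx$ displays $\mk^{\ell'}$ and $|V\cap Vg|\ge\theta|V|$, then $g=e$ and $\ell=\ell'$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Lambda=\max_S|L_S|$ and $\kappa=\theta/(10\sigma(1+\sigma)^2\Lambda)$. By (F2), $V$ has a packing $\pk$ whose cores cover at least $(1-\theta^2/10)|V|$ points. Obtain $\mk^\ell$ by giving each tile $c\in\pk$ a label $w_c^\ell$, uniformly distributed in the appropriate set $L_S$, with all labels independent. We will bound the probability of failure by $2^{-\Omega(|V|)}$ for each $\ell$ in (M1) and for each $(\ell,\ell',g)$ in (M2). Since $g\in V^{-1}V$, there are only polynomially many cases, so this suffices.

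\emph{Proof of (M1).} A violation specifies a packing by data tiles, the cell containing $vx$ for each $v\in V$ outside their cores, and the set $\pk'\subset\pk$ of tiles of $\mk^\ell$ that $x$ follows. There are at most $2^{\Hb(1/m)|V|}$ choices for the base points of the data tiles, then $2^{\delta|V|}$ for their shapes by (F1), and $2^{t|V|}$ for their labels. There are at most $Q^{4\theta|V|}$ choices of cells and $2^{|V|/m}$ choices of $\pk'$. The total is at most $2^{(t+\theta+4\theta\log Q)|V|}$.

The data tiles and the cells determine $x$ within $2\epsilon$ in $d_V$. So the label of each tile of $\pk'$ is confined to a given $d_{S^\circ}$-ball of radius $3\epsilon$. Such a ball contains at most $1+|S|^2$ words of $L_S$, so it has probability at most $2^{-(t'-\theta)|S|}$. The tiles of $\pk'$ cover at least $(1-2\theta)|V|$ points. The required bound now follows from \eqref{eq:theta}.

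\emph{Proof of (M2).} Fix $(\ell,\ell',g)$ with $|V\cap Vg|\ge\theta|V|$ and with $g\ne e$ or $\ell\ne\ell'$. Note that $gx$ follows $(S,h,w)$ exactly when $x$ follows $(S,hg,w)$. Write $\mk^{\ell'}g$ and $\pk g$ for the packings translated in this way.

Call $c\in\pk$ \emph{testable} if $c\subset Vg$ and at most $\theta|c|$ of its points lie outside the cores of $\pk g$. All but $\theta^2|V|/5$ points of $V\cap Vg$ lie in tiles of $\pk$ contained in $Vg$, provided that $V$ is sufficiently invariant. Those of these tiles that are not testable have total size at most $\theta|V|/10$. So there are at least $\theta|V|/(2\sigma)$ testable tiles.

A testable tile $c=(S,h)$ \emph{fails} if no point of $X$ follows both $(S,h,w_c^\ell)$ and all the tiles of $\mk^{\ell'}g$ that meet $c$. We claim that this has probability at least $1/\Lambda$.

Suppose first that $\ell=\ell'$ and $|S^\circ h\cap S^\circ hg|\ge\theta|S|$. Put $u=hgh^{-1}\ne e$, and let $w\in L_S$ be the witness for $u$, so that $d(suw,sw)>10\epsilon$ for some $s$ with $s,su\in S^\circ$. If $x$ follows both $(S,h,w)$ and $(S,hg,w)$, then $suhx=shgx$ is within $\epsilon$ of both $suw$ and $sw$, which is impossible. So $c$ fails when $w_c^\ell=w$.

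In the remaining case, condition on all labels other than $w_c^\ell$. All but $2\theta|S|$ points of $S^\circ h$ lie in cores of tiles of $\mk^{\ell'}g$ whose labels are now fixed. By specifying a cell at each of the other points, we see that the values of $w_c^\ell$ for which $c$ does not fail lie in at most $Q^{2\theta|S|}$ sets of $d_{S^\circ}$-diameter at most $4\epsilon$. Since $Q^{2\theta|S|}<2^{t'|S|}$, some word of $L_S'$ makes $c$ fail. This proves the claim.

Each failure event involves at most $1+\sigma$ labels, and each label is involved in at most $1+\sigma$ events. So we can select at least $\theta|V|/(2\sigma(1+\sigma)^2)$ events that involve disjoint sets of labels. They are independent. By Chernoff's bound, more than $2\kappa|V|$ of them occur, except with probability $2^{-\Omega(|V|)}$. In that case every $x\in X$ fails to follow more than $2\kappa|V|$ tiles of $\mk^\ell$ and $\mk^{\ell'}g$ combined, as required.
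\end{proof}

\section{Almost Borel universality}\label{sec:almost}

We keep the notation of Section~\ref{sec:markers} and fix a free Borel system $Y$. Theorem~\ref{thm:main} will follow from Proposition~\ref{prop:gen} and the next statement.

\begin{prop}\label{prop:channel}
There are a full invariant set $Y_\infty\subset Y$, an equivariant Borel map $\pi$ from $Y_\infty$ to a free system $M$, and a Borel function $r:M\to\N$, with the following properties.
\begin{enumerate}
\item[(i)] $\int r\circ\pi\,d\mu>t_0$ for every invariant probability measure $\mu$. If $h(\C)=\infty$, these integrals can all be made infinite.
\item[(ii)] For every Borel $b$ with $b(y)\in\{0,1\}^{r(\pi y)}$ there is an equivariant Borel map $\rho:Y_\infty\to X$ such that $\rho(y)=\rho(y')$ implies $(\pi,b)(y)=(\pi,b)(y')$.
\end{enumerate}
\end{prop}

\subsection{Choosing the tiles and markers}
We construct levels $n_0<n_1<\cdots$, packings $\tau_j$ of level $n_j$, and marker sets $Z_j$. Put
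\[
N_j=K_j\cup\bigcup_{S\in\Sh_{n_j}}SS^{-1},\qquad U_{-1}=N_0,\qquad\Gamma_0=\emptyset,\qquad\beta_j=2^{-j-1}\kappa .
\]
A tile of level $n_j$ that contains $y$ is contained in $N_jy$. For $j\ge1$, the region damaged by the $j$-th gluing will be
\[
\Gamma_j=\{y:N_jy\text{, with }N_j\text{ replaced by }N_{j-1},\text{ lies in no single core of }\tau_j\},
\]
that is, the set of $y$ for which $N_{j-1}y$ is not contained in any one core of $\tau_j$. At stage $j\ge0$ the finite set $U_{j-1}$ is known. Put $\alpha_j=\beta_j/(2|U_{j-1}|)$ and proceed as follows.

\emph{The level.} If $j\ge1$, choose $n_j$ so large that (F3) applies from $n_{j-1}$ to $n_j$, that $\epsilon_{n_j}\le2^{-j-1}\epsilon$, and that $\Gamma_j$ is $\alpha_j$-thin for every packing $\tau_j$ given by Lemma~\ref{lem:local}. The last requirement can be met by (F1), and the invariance needed to witness thinness does not depend on the coloring. For every $j\geq0$, let $R_j\supset K_j$ be a symmetric set as in Lemma~\ref{lem:local} for the level $n_j$.

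\emph{The markers.} Choose $V_j$ so invariant that Lemma~\ref{lem:marker} gives markers $\mk_j^\ell$ on it, that $|V_j|\ge\max(|R_j|,2/\alpha_j)$, that $|N_0V_j\setminus V_j|\le\theta|V_j|$, and that for all $y$
\begin{gather}
|V_jy\cap(B_0\cup\dots\cup B_{j-1}\cup\Gamma_j)|\le\kappa|V_j|,\label{eq:thin}\\
\text{the cores of the tiles of $\tau_0$ inside $V_jy$ cover at least $(1-\theta)|V_j|$ points.}\label{eq:cover}
\end{gather}
Here $B_i$ is the $\beta_i$-thin set defined below at stage $i$. Both conditions can be arranged before the coloring that defines $\tau_j$ is chosen.

\emph{Their positions.} Take $H\supset V_j^{-1}V_j$ with $|H|=|V_j|^2$, and a maximal Borel set $Z_j$ with the sets $Hz$ pairwise disjoint. Each set $V_jy$ meets at most one of the sets $V_jz$, $z\in Z_j$. The set $V_jZ_j$ is $(2/|V_j|)$-thin, hence $\alpha_j$-thin.

Put $A=H^{-1}H$, so that $AZ_j=Y$ and $|AR_jA|\le|V_j|^9$. By (B1) there is a Borel map $\zeta_j:Z_j\to\{1,\dots,|V_j|^9\}$ that takes different values at distinct points $z$ and $z'\in AR_jAz$. Extend it by $0$ off $Z_j$. (Using polynomially many labels to separate nearby markers is an idea of \cite{ST}.)

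\emph{The packing.} Write $y=az$ with $z\in Z_j$ and with $a\in A$ first in a fixed order, and set $\chi_j(y)=(a,\zeta_j(z))$. This is an $R_j$-coloring. Indeed, if $y=az$ and $ry=az'$ with $r\in R_j\setminus\{e\}$, then $z'=a^{-1}raz\ne z$, so $\zeta_j(z')\ne\zeta_j(z)$. Let $\tau_j$ be the packing that $\chi_j$ determines by Lemma~\ref{lem:local}, and put
\[
B_j=V_jZ_j\cup\Gamma_j,\qquad B_j^+=U_{j-1}B_j .
\]
Then $B_j$ is $2\alpha_j$-thin, and $\mu(B_j^+)\le\beta_j$ for every invariant probability measure $\mu$.

\emph{The window.} Let $\psi_j(y)$ record $\chi_j(y)$, whether $y\in B_j^+$, and the shape of the tile of $\tau_j$ based at $y$, if there is one. This is determined by the values of $\zeta_j$ on $U_j'y$, for some finite set $U_j'$. Choose a finite symmetric set $U_j\supset U_{j-1}\cup V_jV_j^{-1}V_jU_j'$. This completes stage $j$.

Let $Y_\infty$ be the set of $y$ such that each point of $Gy$ lies in only finitely many $B_j^+$. It is full by the Borel--Cantelli lemma. The sets
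\[
A_j=Y_\infty\setminus\bigcup_{i>j}B_i^+\qquad(j\ge-1)
\]
increase to $Y_\infty$. If $y\in A_j$, then $U_jy$ misses $B_i$ for every $i>j$.

\subsection{From labeled packings to orbits}
Say that a map $\rho$ \emph{follows} a labeled tile $(S,p,w)$ of $Y$ if $d_{S^\circ}(\rho(p),w)\le\epsilon$.

\begin{lem}\label{lem:trace}
For every labeled packing $\xi$ of $Y_\infty$ of level $n_0$, there is an equivariant Borel map $\rho:Y_\infty\to X$ that follows every tile of $\xi$ not contained in $\bigcup_j\Gamma_j$.
\end{lem}

\begin{proof}
Label the tiles of $\tau_1,\tau_2,\dots$ inductively. A tile of $\tau_j$ receives a word that glues, as in (F3), the labeled tiles of the preceding stage that lie in its core. For $j=1$ these are tiles of $\xi$. Only finitely many configurations occur at each stage, so the choices can be made in a Borel way.

For a tile $(T,p,w)$ of stage $j$, define $\rho_j(sp)=sw$ for $s\in T^\circ$. If a tile of stage $j-1$ contains a point outside $\Gamma_j$, then it lies in a core of $\tau_j$, and on its core $d(\rho_j,\rho_{j-1})\le\epsilon_{n_{j-1}}$. Each $y\in Y_\infty$ lies outside $\Gamma_j$ for all large $j$, so $\rho(y)=\lim_j\rho_j(y)$ exists. For each $g$ and all large $j$, the points $y$ and $gy$ lie in the same core of $\tau_j$, so $\rho(gy)=g\rho(y)$.

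Finally, a tile of $\xi$ that has a point outside every $\Gamma_j$ lies in a nested sequence of cores, one from each stage. It is therefore traced within $\sum_j\epsilon_{n_j}\le\epsilon$.
\end{proof}

We apply the lemma to the following packing $\xi$. At each $z\in Z_j$ place a copy of $\mk_j^{\zeta_j(z)}$ on $V_jz$, and keep those of its tiles that miss $V_iZ_i$ for all $i>j$. Add the tiles of $\tau_0$ that miss $V_iZ_i$ for all $i\ge0$, labeled by data words in any Borel way. Let $\rho$ be the resulting map.

\subsection{Reading the markers}

\begin{lem}\label{lem:read}
Let $y\in Y_\infty$, and suppose that $V_jV_j^{-1}V_jy$ misses $B_i$ for all $i>j$. Then $\rho(y)$ displays $\mk_j^\ell$ if and only if $\zeta_j(y)=\ell$.
\end{lem}

\begin{proof}
Write $V=V_j$. Suppose that $z\in Z_j$ and that $Vz$ misses $B_i$ for all $i>j$. Then all tiles of the marker at $z$ belong to $\xi$, and any that $\rho$ does not follow meets $\Gamma_1\cup\dots\cup\Gamma_j$. By \eqref{eq:thin}, $\rho(z)$ displays $\mk_j^{\zeta_j(z)}$. Taking $z=y$ proves one implication.

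Conversely, suppose that $\rho(y)$ displays $\mk_j^\ell$. If some $z=gy\in Z_j$ has $|Vg\cap V|\ge\theta|V|$, then the previous paragraph applies to $z$. By (M2), $z=y$ and $\zeta_j(y)=\ell$.

Suppose there is no such $z$. Start with the tiles of $\tau_0$ inside $Vy$. At most one set $Vz$ with $z\in Z_j$ meets $Vy$. Remove the tiles that meet it; they lie in $Vy\cap N_0Vz$, which has at most $2\theta|V|$ points. Also remove the tiles that meet $B_0\cup\dots\cup B_{j-1}\cup\Gamma_j$; by \eqref{eq:thin} they cover at most $\sigma\kappa|V|\le\theta|V|$ points. The remaining tiles are data tiles of $\xi$ that $\rho$ follows. By \eqref{eq:cover} their cores cover at least $(1-4\theta)|V|$ points. This contradicts (M1).
\end{proof}

Let $\psi(y)$ be the sequence whose $j$-th term, for $j\geq0$, is $\psi_j(y)$ if $y\in A_j$ and a blank otherwise. Put $\pi(y)=(\psi(gy))_{g\in G}$. This map does not depend on the data words.

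\begin{lem}\label{lem:factor}
Every $\pi(y)$ has trivial stabilizer, and $\rho(y)=\rho(y')$ implies $\pi(y)=\pi(y')$.
\end{lem}

\begin{proof}
Given $g\ne e$, take $j$ so large that $g\in R_j$ and $y,gy\in A_j$. Then $\chi_j(gy)\ne\chi_j(y)$, which proves the first assertion.

Suppose that $\rho(y)=\rho(y')$. If $y,y'\in A_j$, then Lemma~\ref{lem:read} applies at $uy$ and $uy'$ for every $u\in U_j'$, so $\psi_j(y)=\psi_j(y')$. In particular, both points or neither lie in $A_{j-1}=A_j\setminus B_j^+$. If neither point lies in $A_j$, then neither lies in $A_{j-1}$. Both lie in $A_j$ for large $j$, so downward induction gives $\psi(y)=\psi(y')$. Now apply this to $gy$ and $gy'$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition~\ref{prop:channel}]
Let $M$ be the free part of the shift space in which $\pi$ takes its values. Put $r(\pi y)=\lfloor t|S|\rfloor$ if $y\in A_{-1}$ is the base point of a tile of $\tau_0$ of shape $S$, and $r(\pi y)=0$ otherwise. This is a Borel function of $\psi(y)$.

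Such a tile misses every $B_i$, so it belongs to $\xi$ and $\rho$ follows it. Label it with the data word indexed by $b(y)$. Data words are more than $10\epsilon$ apart, so $\rho(y)$ and $\pi(y)$ determine $b(y)$. With Lemma~\ref{lem:factor}, this gives (ii).

The tiles of $\tau_0$ cover measure at least $1-\theta$, and those based outside $A_{-1}$ cover at most $\sigma\sum_j\beta_j\le\theta$. Hence $\int r\circ\pi\,d\mu\ge(t-\theta)(1-2\theta)>t_0$.

Now suppose that $h(\C)=\infty$. We modify each stage $j\ge1$ so that it stores further data. Put $\gamma_j=\alpha_j/8$. Choose $\epsilon_j'>0$ such that every shape $S$ of large level has $2^{\lceil|S|/\gamma_j\rceil}$ words that are more than $2\epsilon_j'$ apart in $d_{S^\circ}$. Take $n_j$ and all later levels so large that this holds at level $n_j$, that $\sum_{i\ge j}\epsilon_{n_i}\le\epsilon_j'$, and that $\Gamma_j$ as defined above is $(\alpha_j/2)$-thin.

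The tiles subdivided in the proof of Lemma~\ref{lem:local} can be taken as large as we wish. In each of them, by a rule that depends only on its shape, declare \emph{special} some tiles of $\tau_j$ that fill a fraction between $\gamma_j$ and $2\gamma_j$ of it. Add the special tiles to $\Gamma_j$, which remains $\alpha_j$-thin, and let $\psi_j$ record whether the tile based at $y$ is special. Their union has measure at least $\gamma_j/2$. Decrease the numbers $\beta_i$, $i>j$, so that the special tiles based in $A_j$ still cover measure at least $\gamma_j/4$.

In Lemma~\ref{lem:trace}, label each special tile by any of the separated words just chosen, instead of by gluing. Since these tiles lie in $\Gamma_j$, Lemmas~\ref{lem:trace}--\ref{lem:factor} hold with the same proofs. A special tile based at $y\in A_j$ is traced within $\epsilon_j'$, so its label can be read from $\rho(y)$ and $\pi(y)$. We may therefore add $\lceil|S|/\gamma_j\rceil$ to $r(\pi y)$. The function $r$ stays finite, because each point of $Y_\infty$ lies in finitely many $\Gamma_j$. Each stage adds at least $1/4$ to its integral.
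\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $h(\C)=0$, then $Y$ is null and there is nothing to prove. If $0<h(\C)<\infty$, then by Lemma~\ref{lem:reduce}(a) we may assume that all ergodic measures have entropy at most $t_0-\eta$, for some $\eta>0$ and $0<t_0<h(\C)$. In this case, and also when $h(\C)=\infty$, the maps $\pi$ and $r$ of Proposition~\ref{prop:channel} satisfy the hypothesis of Proposition~\ref{prop:gen}. Take $b$ from the latter. The corresponding map $\rho$ is injective on a full invariant set.
\end{proof}

\section{Borel universality for subshifts}\label{sec:borel}

For a subshift with specification, gluing is exact and damages nothing. One stage of markers will therefore be enough.

\begin{proof}[Proof of Theorem~\ref{thm:borel}]
By Theorem~\ref{thm:main}, Proposition~\ref{prop:examples}(a) and Lemma~\ref{lem:reduce}(b), we may assume that $Y$ has no invariant probability measure. Choose a finite $K=K^{-1}\ni e$ such that any admissible patterns on finitely many finite sets $A_i$, with $KA_i\cap A_j=\emptyset$ for $i\ne j$, occur together in a point of $X$. For a finite subset $c$ of an orbit, put $c^-=\{y\in c:Ky\subset c\}$.

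Use the flexible family of Proposition~\ref{prop:examples}(a) and the parameters of Section~\ref{sec:markers}. We may take $n_0$ so large that a point which agrees with $w$ on $S^-$ is within $\epsilon$ of $w$ in $d_{S^\circ}$.

We claim that for every labeled packing $\xi$ of $Y$ there is an equivariant Borel map $\rho:Y\to X$ that follows \emph{all} its tiles. On each tile $c$, prescribe the restriction of its label to $c^-$. If $X$ is hereditary, put $0$ everywhere else; the result lies in $X$ by the choice of $K$ and compactness.

If instead $Y$ is hyperfinite, write its orbit relation as an increasing union of finite Borel equivalence relations $E_n$. We may assume that the classes of $E_0$ are the tiles and the remaining singletons. To arrange this, pull back the given relations by the map that sends each tile to its base point and fixes all other points. Inductively, give each $E_n$-class $c$ an admissible pattern on $c^-$ that extends the patterns already given to its subclasses. This is possible by the choice of $K$. There are finitely many options for each class, so the choices can be made in a Borel way. Every finite subset of an orbit eventually lies in a single set $c^-$, so the limit configuration on each orbit belongs to $X$. This proves the claim.

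Now carry out only stage $0$ of Section~\ref{sec:almost}. Let $\xi$ consist of the markers on $V_0Z_0$ and the tiles of $\tau_0$ that miss $V_0Z_0$, labeled by data words. All tiles are followed, so the proof of Lemma~\ref{lem:read} applies at every point. Thus $\rho(y)$ determines $\zeta_0$ along the orbit of $y$, whatever the data words are.

Let $R$ be the set of base points of the tiles of $\tau_0$ that miss $V_0Z_0$. It is locally determined by $\zeta_0$. It is syndetic, because in a sufficiently invariant set the tiles of $\tau_0$ cover a fraction at least $1-\theta$, and those meeting $V_0Z_0$ cover a fraction at most $\sigma\beta_0\le\theta$.

Take $f$ vanishing off $R$ as in (B4), and put $\pi(y)=(\zeta_0(gy),f(gy))_{g\in G}$. Let $M$ be the set of configurations with trivial stabilizer in which the set defined by the local rule for $R$ is syndetic, with the same finite witness. This is a free Borel system containing the image of $\pi$. Theorem~\ref{thm:compress} gives a binary function $b$, vanishing off $R$, with $(\pi,b)$ injective. Since $tm\ge2$, each shape has at least four data words. Label the tile based at $p\in R$ by a word that encodes $(f(p),b(p))$. Then $\rho(y)$ determines $(\pi,b)(y)$, and hence $y$.
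\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Zd}]
Chandgotia and Unger \cite[Theorem 2.2]{CU} proved, for each such $X$, that the free part of every subshift of entropy less than $h(X)$ embeds in $X$.

Let $W_L$ be the binary subshift in which any two ones are at distance at least $L$. It is faithful and hereditary and has specification, and its entropy is positive and tends to $0$ as $L\to\infty$. Given $0\le t<h(X)$, some Cartesian power $W$ of some $W_L$ therefore has $t<h(W)<h(X)$. By Theorem~\ref{thm:borel}, every free system whose ergodic measures have entropy at most $t$ embeds in the free part of $W$, and hence in $X$. Now apply both parts of Lemma~\ref{lem:reduce}.
\end{proof}

\section{Systems with specification that are not universal}\label{sec:neg}

Both parts of Theorem~\ref{thm:neg} come from one construction. Let $\Xi\subset B^G$ be a nonempty subshift of finite type, defined by allowed patterns on a finite window $W$. Let $X(\Xi)$ be the set of sequences
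\[
(\omega,c_1,c_2,\dots)\in\{0,1\}^G\times\prod_{j\ge1}(B\sqcup\{*\})^G
\]
such that, for all $j$ and $g$:
\begin{itemize}
\item $c_j(g)\ne*$ if and only if $\omega$ has a $1$ in $K_jg$;
\item if $c_j$ has no $*$ on $Wg$, then its pattern there is allowed.
\end{itemize}
This is a compact invariant set. Every $\omega$ occurs, since each $c_j$ may be taken to be a restriction of a point of $\Xi$. In particular the action is faithful. There is just one point with $\omega=0$, and it is fixed; call it $o$.

\begin{lem}\label{lem:XXi}
The system $X(\Xi)$ has specification.
\end{lem}

\begin{proof}
Fix $J$. Given points $x^i=(\omega^i,c_1^i,\dots)$ and finite sets $A_i$ that are sufficiently far apart in terms of $J$, it suffices to find a point whose coordinates $\omega,c_1,\dots,c_J$ agree with those of $x^i$ on $A_i$.

Let $\omega=\omega^i$ on $K_JA_i$, and let $\omega=0$ off these sets. For $j\le J$, the set $P_j$ on which $c_j$ must differ from $*$ is contained in $\bigcup_iK_J^2A_i$. Its part in $K_J^2A_i$ is contained in $\{c_j^i\ne*\}$, and the two sets agree on $A_i$. Put $c_j=c_j^i$ on this part. No window $Wg$ meets two of the sets $K_J^2A_i$, so all patterns are allowed. For $j>J$, let $c_j$ be a restriction of any point of $\Xi$.
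\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
(i) Since $G$ is not amenable, there are a finite set $P$ and a map $f:G\to G$ with $f(g)\in Pg$ such that every point has at least two preimages \cite[Section 4.9]{CC}. So the subshift
\[
\Xi=\{c\in P^G:\text{for each $g$, at least two $p\in P$ satisfy }c(p^{-1}g)=p\},
\]
with window $P^{-1}$, is nonempty. Suppose that $\nu$ is an invariant probability measure on $X(\Xi)\setminus\{o\}$. Then
\[
1\ge\sum_{p\in P}\nu(c_j(e)=p)=\sum_{p\in P}\nu(c_j(p^{-1})=p)\ge2\,\nu(c_j\text{ has no $*$ on }P^{-1}).
\]
The right side tends to $2$ as $j\to\infty$, a contradiction.

(ii) Let $\Xi\subset\{+,-\}^{\Z^d}$ consist of the two checkerboards, and let $X=X(\Xi)$. Let $v\in\Z^d$ act on $Y=\mathbb R/\Z$ by adding $\sum_iv_i\alpha_i$, where $1,\alpha_1,\dots,\alpha_d$ are rationally independent. This is a free system of zero entropy. We show that every equivariant Borel map $\rho:Y\to X$ equals $o$ on a comeager set. (Baire category is used in a similar way in \cite[Section 4]{CU}.)

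Otherwise, the set of $y$ whose image has $\omega(0)=1$ is not meager, so it is comeager in some interval. Finitely many rotates of that interval cover $Y$. Hence, for some $j$ and for $y$ in a comeager invariant set, the coordinate $c_j$ of $\rho(y)$ has no $*$ and is a checkerboard. Let $E$ be the set of $y$ whose image has $c_j(0)=+$. Modulo meager sets, $E+\alpha_1$ is the complement of $E$, and $E+2\alpha_1=E$. By the topological zero-one law for the irrational rotation by $2\alpha_1$, the set $E$ is meager or comeager. Either alternative contradicts the first identity.

It remains to exhibit a flexible marker sequence of positive entropy. For $d=1$, one exists by Lemma~\ref{lem:XXi} and \cite[Proposition 5.4]{CM}. For $d\ge2$, scale the metric so that $X$ has small diameter, put $\delta_n=(n+1)^{-1/2}$, and let $\epsilon_n$ decrease slowly to $0$. Let $C_n$ be a maximal $\epsilon_n$-separated set, for $d_{F_n}$, among the points with $\omega=1$ on $F_n\setminus F_{n-1}$ and $\omega=0$ on $F_{n-1}\setminus F_{n-2}$. Specification makes this sequence flexible. Its entropy is at least $1$, since $\omega$ is unconstrained on $F_{n-2}$.

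Two copies of this frame cannot occur at a displacement $v$ with $0<\|v\|_\infty<2n$. Indeed, by symmetry we may assume that $v_1>0$ and that all $v_i\ge0$. Then the site $(n,v_2-n+1,\dots,v_d-n+1)$ lies in the outer layer of the first frame and in the inner layer of the second. This gives the marker property.
\end{proof}

\section{Further questions and comments}\label{sec:questions}

\begin{enumerate}
\item Is every faithful subshift with specification over an amenable group Borel universal? We have not been able to remove the alternative hypotheses from Theorem~\ref{thm:borel}. They are used only to extend a labeled packing to a configuration. A positive answer to Weiss's question, whether all Borel actions of amenable groups are hyperfinite, would make them unnecessary. We do not know whether there is a converse implication.
\item The systems of Section~\ref{sec:neg} have infinitely many symbolic coordinates. Can the system in Theorem~\ref{thm:neg}(i) be taken to be a subshift?
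\item Does Theorem~\ref{thm:main} survive if the gluing may make a small proportion of mistakes at unspecified places, as in the approximate product property of \cite{ZR}? Our markers tolerate a small proportion of damage, but our placement of the data requires the damaged region to be known in advance.
\item We have not addressed the supports of the image measures. For $\Z^d$, full support is obtained in \cite{CM} when the words of the flexible marker sequence are dense.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{BK} H. Becker and A. S. Kechris, \emph{The descriptive set theory of Polish group actions}, Cambridge University Press, 1996.
\bibitem{Bu} D. Burguet, Topological and almost Borel universality for systems with the weak specification property, \emph{Ergodic Theory Dynam. Systems} 40 (2020).
\bibitem{CC} T. Ceccherini-Silberstein and M. Coornaert, \emph{Cellular automata and groups}, Springer, 2010.
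\bibitem{CM} N. Chandgotia and T. Meyerovitch, Borel subsystems and ergodic universality for compact $\Z^d$-systems via specification and beyond, \emph{Proc. Lond. Math. Soc.} 123 (2021), 231--312.
\bibitem{CU} N. Chandgotia and S. Unger, Borel factors and embeddings of systems in subshifts, arXiv:2203.09359.
\bibitem{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward and R. Tucker-Drob, Borel asymptotic dimension and hyperfinite equivalence relations, \emph{Duke Math. J.} 172 (2023).
\bibitem{DP} A. Danilenko and K. Park, Generators and Bernoullian factors for amenable actions and cocycles on their orbits, \emph{Ergodic Theory Dynam. Systems} 22 (2002).
\bibitem{DJK} R. Dougherty, S. Jackson and A. S. Kechris, The structure of hyperfinite Borel equivalence relations, \emph{Trans. Amer. Math. Soc.} 341 (1994).
\bibitem{DH} T. Downarowicz and D. Huczek, Dynamical quasitilings of amenable groups, \emph{Bull. Pol. Acad. Sci. Math.} 66 (2018), 45--55.
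\bibitem{DWWZ} T. Downarowicz, B. Weiss, M. Wi\c{e}cek and G. Zhang, Universality of $G$-subshifts with specification, arXiv:2504.13307.
\bibitem{FSZ} J. Frisch, B. Seward and A. Zucker, Minimal subdynamics and minimal flows without characteristic measures, arXiv:2203.04875.
\bibitem{GJ} S. Gao and S. Jackson, Countable abelian group actions and hyperfinite equivalence relations, \emph{Invent. Math.} 201 (2015).
\bibitem{H1} M. Hochman, Isomorphism and embedding of Borel systems on full sets, \emph{Acta Appl. Math.} 126 (2013), 187--201.
\bibitem{H2} M. Hochman, Every Borel automorphism without finite invariant measures admits a two-set generator, \emph{J. Eur. Math. Soc.} 21 (2019), 271--317.
\bibitem{KM} A. S. Kechris and B. D. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.
\bibitem{KST} A. S. Kechris, S. Solecki and S. Todorcevic, Borel chromatic numbers, \emph{Adv. Math.} 141 (1999).
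\bibitem{Kr} W. Krieger, On entropy and generators of measure-preserving transformations, \emph{Trans. Amer. Math. Soc.} 149 (1970).
\bibitem{Li} H. Li, Garden of Eden and specification, arXiv:1708.09012.
\bibitem{OW} D. Ornstein and B. Weiss, Entropy and isomorphism theorems for actions of amenable groups, \emph{J. Analyse Math.} 48 (1987).
\bibitem{QS} A. Quas and T. Soo, Ergodic universality of some topological dynamical systems, \emph{Trans. Amer. Math. Soc.} 368 (2016).
\bibitem{RS} E. A. Robinson, Jr. and A. \c{S}ahin, Modeling ergodic, measure preserving actions on $\Z^d$ shifts of finite type, \emph{Monatsh. Math.} 132 (2001).
\bibitem{Se} B. Seward, Krieger's finite generator theorem for actions of countable groups I, \emph{Invent. Math.} 215 (2019).
\bibitem{ST} B. Seward and R. Tucker-Drob, Borel structurability on the 2-shift of a countable group, arXiv:1402.4184.
\bibitem{Ts} A. Tserunyan, Finite generators for countable group actions in the Borel and Baire category settings, \emph{Adv. Math.} 269 (2015).
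\bibitem{ZR} W. Zhang and X. Ren, Ergodic measures of intermediate entropies for amenable group actions with an approximate product property, arXiv:2610.09949.
\end{thebibliography}

\end{document}
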